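\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\bD}{\mathbb D}
\newcommand{\one}{\mathbf 1}
\newcommand{\qd}{\breve q}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\ms}[1]{\lVert #1\rVert_1}

\title{Computing the Independence Polynomial:\\ Polynomial Time at Polynomial Distance from the Roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
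We study the approximation of the multivariate independence polynomial $Z_G(z)$ at complex points of a root-free polydisc around the origin. Suppose that $G$ has $n$ vertices and degree at most $d$, and that the polydisc through $z$ stays root-free when enlarged by a factor $1+\alpha$. Harvey, Srivastava and Vondr\'ak obtained relative error $\epsilon$ in time $(\frac n{\alpha\epsilon})^{O(\log(d)/\sqrt\alpha)}$, and asked whether $\alpha$ can be removed from the exponent.

Our main result is a randomized algorithm with running time $\poly(n,1/\alpha,1/\epsilon)$ on all graphs. The exponent depends on neither the slack nor the degree. We also give a deterministic algorithm with running time $(\frac n{\alpha\epsilon})^{O(\log(\alpha^{-1}\log d))}$, so that the earlier exponent is replaced by its logarithm. Both algorithms solve Weitz's recurrence using sparse polynomials in place of the computation tree.

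As applications, membership in Shearer's region can be tested to inverse polynomial accuracy in randomized polynomial time, and Shearer's lemma in the variable model has a deterministic quasi-polynomial algorithm at inverse polynomial slack. A deterministic algorithm with an absolute constant in the exponent remains open.
\end{abstract}

\section{Introduction}

The \emph{independence polynomial} of a graph $G$ with vertex set $V$ is
\[
Z_G(z)=\sum_{I\subseteq V\text{ independent}}\ \prod_{v\in I}z_v ,\qquad z\in\mathbb C^V .
\]
In statistical physics it is the partition function of the hard core model, and its complex roots govern phase transitions. In combinatorics, its roots nearest the origin determine exactly when the conclusion of the Lov\'asz Local Lemma (LLL) holds \cite{Shearer,SS}. They also mark a computational boundary. Inside a root-free polydisc, $Z_G$ can be approximated efficiently on graphs of bounded degree \cite{HSV,PR}. Beyond the worst-case root on the negative axis, approximation is NP-hard \cite{GGS}.

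This paper is about the cost of approaching that boundary. In the algorithms just cited, the exponent of the running time grows like a power of the inverse distance to the boundary. The applications to the LLL, however, need evaluations at distance $1/\poly(n)$. We show that such evaluations take polynomial time.

\subsection{Our results}

The \emph{Shearer region} of $G$ is the set
\[
\cS=\{\,p\in[0,\infty)^V : Z_G(z)\ne0\text{ for all }z\in\mathbb C^V\text{ with }|z|\le p\,\},
\]
where moduli and inequalities are taken in each coordinate. It is open in $[0,\infty)^V$. A point $z$ has \emph{slack} $\alpha$ if $(1+\alpha)|z|\in\cS$. A number $\widehat Z$ approximates $Z$ with \emph{relative error} $\epsilon$ if $|\widehat Z-Z|\le\epsilon|Z|$. Throughout, $n=|V|$, and $d\ge3$ is the maximum degree (or $3$, if that is larger). Running times count arithmetic operations and comparisons.

\begin{theorem}[\textbf{Fully polynomial approximation of $Z_G$}]\label{thm:rand}
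There is a randomized algorithm that takes a graph $G$, parameters $\alpha,\epsilon\in(0,1]$ and a point $z\in\mathbb C^V$ with slack $\alpha$, runs in time $\poly(n,1/\alpha,1/\epsilon)$, and with probability at least $3/4$ approximates $Z_G(z)$ with relative error $\epsilon$.
\end{theorem}

\begin{theorem}[\textbf{Deterministic approximation of $Z_G$}]\label{thm:det}
The same problem has a deterministic algorithm with running time
\[
\Big(\frac n{\alpha\epsilon}\Big)^{O(\log(\alpha^{-1}\log d))}.
\]
\end{theorem}

The main theorem of Harvey, Srivastava and Vondr\'ak \cite[Theorem 1.1]{HSV} solves this problem deterministically with exponent $O(\log(d)/\sqrt\alpha)$. Their Question~1 asks for exponent $O(\log d)$, and their discussion of it considers randomized methods. Theorem~\ref{thm:rand} answers the question affirmatively, with exponent $O(1)$. Theorem~\ref{thm:det} answers it deterministically when $\alpha\ge d^{-O(1)}$, and it is quasi-polynomial for all values of the parameters.

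\paragraph{Remark: Dependence on the slack.}
Some dependence on $\alpha$ is unavoidable, since approximation is \#P-hard at slack $n^{-2n}$ \cite[Appendix E]{HSV}. It is also shown in \cite[Appendix G]{HSV} that the errors in Weitz's computation tree can decay as slowly as $1-O(\sqrt\alpha)$ per level. That limits algorithms which enumerate the tree, and ours do not enumerate it.

\paragraph{Remark: One computation for the whole polydisc.}
The randomized algorithm does not use the phases of $z$. It produces a data structure of polynomial size that, with probability $3/4$, is correct at all points $z'$ with $|z'|\le|z|$ simultaneously. In particular it is correct for all induced subgraphs (Theorem~\ref{thm:sketch}).

\paragraph{Application 1: Testing membership in Shearer's region.}
For $p\in[0,\infty)^V$ let $\lambda_G(p)=\sup\{t: tp\in\cS\}$.

\begin{theorem}\label{thm:member}
Given $G$, $p\ne0$ and $\epsilon\in(0,1]$, a number $t$ with $t\le\lambda_G(p)\le(1+\epsilon)t$ can be computed in randomized time $\poly(n,1/\epsilon)$, and in deterministic time $(n/\epsilon)^{O(\log(n/\epsilon))}$. Within the same bounds one can distinguish $(1+\epsilon)p\in\cS$ from $p\notin\cS$.
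\end{theorem}

The previous bound was $(n/\epsilon)^{O(\sqrt{n/\epsilon}\,\log d)}$, and testing to inverse polynomial accuracy in polynomial time was left open \cite[Theorem 1.3 and Appendix E]{HSV}. The number $\lambda_G(\one)$ is the smallest modulus of a root of the univariate independence polynomial. If $G$ is the line graph of $G'$, then $\lambda_G(\one)^{-1/2}$ is the largest root of the matching polynomial of $G'$. Both quantities therefore have fully polynomial randomized approximation schemes on all graphs. See \cite{AOSS} for the approximation of largest roots from leading coefficients.

\paragraph{Application 2: A deterministic algorithm for Shearer's lemma.}
Let $n$ events be determined by $m$ independent bits. Join two events in $G$ if they depend on a common bit, and let $p$ be the vector of their probabilities. Assume that these probabilities, conditioned on any partial assignment, can be computed in polynomial time.

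\begin{theorem}\label{thm:lll}
If $(1+\alpha)p\in\cS$ with $\alpha\in(0,1]$, then an assignment avoiding all the events can be found deterministically in time $(nm/\alpha)^{O(\log(nm/\alpha))}$.
\end{theorem}

This is the rounding method of \cite[Theorem 1.4]{HSV}, whose exponent was $O(\sqrt{m/\alpha}\,\log d)$.

\subsection{Related work}

The recurrence that we use is due to Weitz \cite{Weitz}, and its analysis throughout $\cS$ is due to \cite{HSV}. Barvinok's interpolation method \cite{Barvinok}, as implemented by Patel and Regts \cite{PR}, gives exponent $O(\log(d)/\alpha)$ in a root-free disc. Later papers found root-free regions outside the disc, for example \cite{PeR,BCSV}. In the algorithms they lead to, the exponent still depends on the degree and on the distance to the boundary.

The closest recent work is by Yin and Zhang \cite{YZ}. Among other results, they give a deterministic $(n/\epsilon)^{O_\delta(1)}$ time algorithm for the hard core model at activities $0\le\lambda\le(1-\delta)\lambda_c(d)$, where $\lambda_c(d)$ is the tree uniqueness threshold and $d$ may grow with $n$. They store the values of the tree recurrence as short sums of products, and compress these sums after each multiplication. Our algorithms share this representation. Their compression is accurate in $L^2$ under a Markov chain, and is applied under a high temperature condition. They reach other parameters by analytic extrapolation, so the exponent depends on the slack. Our compressions are accurate on the whole polydisc, and this is what allows us to work next to a root. The last stage of our deterministic algorithm (Section~\ref{sec:finish}) is an adaptation of their method. For fixed slack and growing $d$, their bound is polynomial in their regime, whereas Theorem~\ref{thm:det} has a factor $\log\log d$ in the exponent.

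Several other ingredients are borrowed. Sparsifying a convex combination by sampling is Maurey's method \cite{Pisier}. Storing samples in the cells of a dynamic program is familiar from the counting of words accepted by automata \cite{ACJR}. Replacing a product of two lists by the edges of a sparse graph is the idea behind derandomized squaring \cite{INW,RV}, and our sparse graphs come from \cite{BSS}. The doubling scheme of Section~\ref{sec:double} is Newton's iteration for power series \cite{BK}, in a subtraction-free form like that of \cite{PSS}.

\subsection{Techniques}

Weitz's tree has a node for each of exponentially many pairs $(S,u)$, where $S$ is a set of surviving vertices and $u\in S$. All the nodes with the same $u$ are evaluations of one power series $R_u$, with the variables outside $S$ set to zero. After a change of sign, $R_u$ has nonnegative coefficients whose sum is less than $1$. It is therefore close, on the entire polydisc, to an average of polynomially many of its monomials.

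We build such averages one degree at a time, by substituting the current averages into the recurrence and resampling. The result satisfies the recurrence up to a small additive residual. The main point of the analysis is that such a residual is amplified only polynomially. The reason is that an additive error at a child acts as a multiplicative change in the activity of its parent, and the slack absorbs this change.

For the deterministic algorithm, we view the product of two sparse polynomials as a weighted bipartite graph. Its value at any point is a bilinear form on this graph, so a spectral sparsifier preserves all values at once. Each sparsified product increases the number of terms by a polynomial factor, and we must keep the depth of the computation small. Newton's iteration reaches degree $H$ in depth $O(\log H)$. At $H\approx\alpha^{-1}\log(d/\alpha)$, the equation for the remaining terms is a high temperature one, and the method of \cite{YZ} solves it.

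\section{Overview of the method}\label{sec:overview}

\paragraph{Normalization.}
Delete the vertices with $z_v=0$. Divide the given slack by $4$ and call the result $\alpha$. Choose a rational vector $p$ with $(1+\alpha)|z|\le p\le(1+\alpha)^2|z|$. Since $(1+\alpha)^3\le1+4\alpha$, we have
\begin{equation}\label{eq:norm}
(1+\alpha)p\in\cS,\qquad z_v=-p_vx^*_v\quad\text{with}\quad|x^*_v|\le\frac1{1+\alpha}.
\end{equation}
Let $\bD$ be the closed unit polydisc in $\mathbb C^V$. For $A\subseteq V$, let $\sigma_A$ be the substitution that sets $x_v=0$ for all $v\in A$.

\paragraph{Occupation ratios.}
Let $\Gamma^+(u)$ consist of $u$ and its neighbors. For $S\subseteq V$ and $u\in V$ put
\[
\qd_S(x)=\sum_{I\subseteq S\text{ independent}}\ \prod_{v\in I}(-p_vx_v),\qquad
R_u=1-\frac{\qd_V}{\qd_{V\setminus\{u\}}}=\frac{p_ux_u\,\qd_{V\setminus\Gamma^+(u)}}{\qd_{V\setminus\{u\}}}.
\]
By \eqref{eq:norm}, no $\qd_S$ vanishes on $(1+\alpha)\bD$. So all ratios of these polynomials have absolutely convergent Taylor series there.

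\paragraph{A quadratic recurrence.}
List the neighbors of $u$ as $c_1,\dots,c_{d_u}$, and put $A_{u,j}=\{u,c_1,\dots,c_{j-1}\}$. A \emph{type} is a pair $(u,i)$ with $1\le i\le d_u+1$. The set $\cT$ of types has at most $n^2$ elements. Define
\[
y_{u,i}=\frac{p_ux_u\,\qd_{V\setminus\Gamma^+(u)}}{\qd_{V\setminus A_{u,i}}},\qquad
a_{u,i}=p_ux_u,\qquad
B(\phi,\psi)_{u,i}=\sum_{j=i}^{d_u}(\sigma_{A_{u,j}}\phi_{c_j,1})\,\psi_{u,j}.
\]
Thus $y$ and $a$ are vectors indexed by $\cT$, the map $B$ is bilinear, and $y_{u,1}=R_u$. We write $[\phi]_m$ for the part of $\phi$ of total degree $m$, and use $[\phi]_{<h}$, $[\phi]_{[h,2h)}$ and so on in the same way. The notation $\phi\succeq0$ means that all coefficients are nonnegative. Put
\[
t=1+\alpha/2,\qquad g_\tau=y_\tau(t\one)\quad(\tau\in\cT).
\]

\begin{lemma}[\textbf{Recurrence}]\label{lem:rec}
We have $y_{u,j+1}=y_{u,j}(1-\sigma_{A_{u,j}}R_{c_j})$ and
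\begin{equation}\label{eq:rec}
y=a+B(y,y).
\end{equation}
Moreover $y\succeq0$, and $tp_u=g_{u,d_u+1}\le\dots\le g_{u,1}\le1-\alpha/4$.
\end{lemma}

\begin{proof}
The first identity holds because $1-\sigma_{A_{u,j}}R_{c_j}=\qd_{V\setminus A_{u,j}}/\qd_{V\setminus A_{u,j+1}}$. Summing $y_{u,j}-y_{u,j+1}$ over $j\ge i$ and using $y_{u,d_u+1}=p_ux_u$ gives \eqref{eq:rec}. Since $y$ has no constant term, \eqref{eq:rec} gives $y\succeq0$ by induction on the degree. The first identity then shows that $g_{u,j}$ decreases in $j$.

Each $\qd_S$ is positive at $(1+\alpha)\one$, since it equals $1$ at the origin and has no zero on the segment in between. Hence $R_u((1+\alpha)\one)<1$. As $R_u\succeq0$ has no constant term, $R_u(t\one)\le t/(1+\alpha)\le1-\alpha/4$.
\end{proof}

\begin{claim}\label{clm:reduce}
Let $\xi=\alpha\epsilon/(8n)$. Order $V$ as $v_1,\dots,v_n$, and let $x^{(i)}$ be $x^*$ with the coordinates $v_1,\dots,v_{i-1}$ set to zero. Approximations of the numbers $R_{v_i}(x^{(i)})$ with additive error $\xi$ yield an approximation of $Z_G(z)$ with relative error $\epsilon$.
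\end{claim}

\begin{proof}
The product $\prod_i(1-R_{v_i}(x^{(i)}))$ telescopes to $Z_G(z)$. Each factor has modulus at least $\alpha/4$, so it is known with relative error $\epsilon/(2n)$. Finally, $e^{\epsilon/2}-1\le\epsilon$.
\end{proof}

\paragraph{Two norms.}
For a real power series $\phi=\sum_\mu c_\mu x^\mu$, define the \emph{mass} and the \emph{test norm} by
\[
\ms\phi=\sum_\mu|c_\mu|,\qquad\nm\phi=\sum_m\max_{x\in\bD}\big|[\phi]_m(x)\big| .
\]
Then $\nm\phi\le\ms\phi$, with equality if $\phi\succeq0$. Discarding some of the degrees increases neither norm. For a vector indexed by $\cT$, put $\nm\phi=\max_\tau\nm{\phi_\tau}/g_\tau$, and likewise for the mass. The weights $g_\tau$ appear only in the analysis. Lemma~\ref{lem:rec} gives
\begin{equation}\label{eq:basic}
\ms a\le1,\qquad\ms{B(\phi,\psi)}\le d\,\ms\phi\ms\psi,\qquad\ms{[y]_{\ge h}}\le t^{-h}.
\end{equation}

\paragraph{The randomized algorithm.}
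The parameters are a degree bound $h$ and a sample size $M$.
\begin{enumerate}
\item Set $Y=a$.
\item For $m=2,\dots,h-1$ do the following.
\begin{enumerate}
\item Expand $P=[B(Y,Y)]_m$ explicitly.
\item For each type $\tau$ with $P_\tau\ne0$, draw $M$ monomials of $P_\tau$ independently, with probabilities proportional to their coefficients. Add their sum, multiplied by $P_\tau(\one)/M$, to $Y_\tau$.
\end{enumerate}
\item Return $Y_{u,1}$ as the approximation to $R_u$.
\end{enumerate}
Each $Y_\tau$ has at most $hM$ terms, so the running time is $\poly(n,h,M)$.

\section{The analysis}

We use real-valued functions on subsets of $V$, with $(\sigma_A\phi)(S)=\phi(S\setminus A)$. A convergent series $\phi$ is identified with the set function $S\mapsto\phi(\one_S)$, and a number with a constant function. This identification respects products and the maps $\sigma_A$, so $B$ is defined on set functions too. The symbol $\le$ compares set functions pointwise, in each type. Fix
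\[
\gamma=\frac{\alpha^3}{144d^2}.
\]

\subsection{A supersolution with additive margin}

The following lemma converts multiplicative slack in the activities into additive slack in the recurrence.

\begin{lemma}\label{lem:super}
There is a vector $w$ of set functions with $0\le w\le2g$ and $a+B(w,w)+\gamma g\le w$.
\end{lemma}

\begin{proof}
Let $f_\tau(S)=y_\tau(t\one_S)$, so that $f\le g$. Put $\omega=t^{1/d}$ and $\beta=\alpha^2/(36d^2)$. Define
\[
w_{u,i}=\omega^k\big(f_{u,i}/t+(k+1)\beta g_{u,i}\big),\qquad\text{where }k=d_u+1-i .
\]
Since $\omega^k\le t\le3/2$, we have $w\le f+3d\beta g\le2g$.

Fix $u$ and $j\le d_u$, and let $k=d_u+1-j$. Write $r_j=\sigma_{A_{u,j}}f_{c_j,1}$ and $s_j=\sigma_{A_{u,j}}w_{c_j,1}$. By Lemma~\ref{lem:rec},
\[
1-r_j\ge\alpha/4,\qquad f_{u,j}(1-r_j)=f_{u,j+1},\qquad g_{u,j}(1-r_j)\ge g_{u,j}(1-r_j(V))=g_{u,j+1}.
\]
Bernoulli's inequality gives $1-1/\omega\ge(1-1/t)/d\ge\alpha/(3d)$. Therefore
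\[
s_j-r_j\le3d\beta=\frac{\alpha^2}{12d}\le(1-r_j)(1-1/\omega),
\]
that is, $1-s_j\ge(1-r_j)/\omega$. It follows that
\[
w_{u,j}(1-s_j)\ge\omega^{k-1}\big(f_{u,j+1}/t+k\beta g_{u,j+1}\big)+\beta g_{u,j}(1-r_j)\ge w_{u,j+1}+\gamma g_{u,j}.
\]
Thus $w_{u,j}-w_{u,j+1}\ge s_jw_{u,j}+\gamma g_{u,j}$. Sum this over $j\ge i$, and add the identity $w_{u,d_u+1}=a_{u,i}+\beta g_{u,d_u+1}$. Since $\beta\ge\gamma$, the lemma follows.
\end{proof}

\subsection{A small residual implies a small error}

\begin{lemma}[\textbf{Stability}]\label{lem:stab}
Let $1\le h\le\infty$. Let $Y\succeq0$ be a vector of power series with no constant term and with all degrees less than $h$. Suppose that the \emph{residual} $\rho=[Y-a-B(Y,Y)]_{<h}$ satisfies $\nm\rho\le\eta\le\gamma/2$. Then
\[
\nm{Y-[y]_{<h}}\le2\eta/\gamma,\qquad Y\le w,\qquad\ms Y\le2 .
\]
The same holds if $a$ and $y$ are replaced by $a(\theta x)$ and $y(\theta x)$ for some $\theta\in(0,1]$.
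\end{lemma}

\begin{proof}
Write $y_m=[y]_m$, $Y_m=[Y]_m$ and $a_m=[a]_m$. Let $\eta_m$ be the vector with entries $\max_\bD|[\rho_\tau]_m|$, so that $\sum_m\eta_m\le\eta g$. For $m\ge1$ define set functions
\[
\hat y_m=a_m+\sum_{0<l<m}B(\hat y_l,\hat y_{m-l})+\eta_m .
\]
By induction, $\hat y_m\ge y_m$. We claim that for $m<h$, for each $S$, and for each $x\in\bD$ that vanishes outside $S$,
\begin{equation}\label{eq:major}
|Y_m(x)-y_m(x)|\le\hat y_m(S)-y_m(S)\qquad\text{in every type}.
\end{equation}
To prove this by induction on $m$, note that $|y_l(x)|\le y_l(S)$. Note also that $\sigma_A$ replaces $x$ by a point that vanishes outside $S\setminus A$. Now apply the inequality
\[
|(b+e)(b'+e')-bb'|\le(|b|+|e|)(|b'|+|e'|)-|b||b'|
\]
to each product in $B$. Its right side increases in each of the four moduli, and \eqref{eq:major} follows.

Next, $\sum_{l\le m}y_l\le a+B(\sum_{l<m}y_l,\sum_{l<m}y_l)$. Induction and Lemma~\ref{lem:super} then give $y\le w$. Put $\kappa=\eta/\gamma$ and $\zeta=(1-\kappa)y+\kappa w$. By bilinearity,
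\[
a+B(\zeta,\zeta)=(1-\kappa)y+\kappa\big(a+B(w,w)\big)-\kappa(1-\kappa)B(w-y,w-y)\le\zeta-\eta g .
\]
The same induction on partial sums now gives $\sum_m\hat y_m\le\zeta\le w$. Hence
\[
\sum_m(\hat y_m-y_m)\le\kappa(w-y)\le2\kappa g .
\]
Taking $S=V$ in \eqref{eq:major} proves the first bound. Taking $x=\one_S$ gives $Y\le\sum_m\hat y_m\le w\le2g$, which proves the other two. For the last statement, observe that Lemma~\ref{lem:super} remains true for the same $w$ when $a$ is decreased to $\theta a$.
\end{proof}

\subsection{The fully polynomial algorithm}

By Claim~\ref{clm:reduce}, the next theorem implies Theorem~\ref{thm:rand}.

\begin{theorem}\label{thm:sketch}
Let $(1+\alpha)p\in\cS$ and $\xi\in(0,1]$. For suitable $h$ and $M$, both at most $\poly(n,1/\alpha,1/\xi)$, the output of the randomized algorithm satisfies, with probability at least $3/4$,
\[
|Y_{u,1}(x)-R_u(x)|\le\xi\qquad\text{for all }u\in V\text{ and all }x\in\bD .
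\]
\end{theorem}

\begin{proof}
Put $h=\lceil3\alpha^{-1}\ln(2/\xi)\rceil$, so that $t^{-h}\le\xi/2$, and put $\delta=\gamma\xi/(16d)$. Call the sampling step for $(\tau,m)$ \emph{good} if
\[
\max_\bD\big|[Y_\tau]_m-P_\tau\big|\le\delta P_\tau(\one).
\]
Condition on all earlier steps. At a fixed $x\in\bD$, the number $[Y_\tau]_m(x)/P_\tau(\one)$ is an average of $M$ independent variables with values in the unit disc and mean $P_\tau(x)/P_\tau(\one)$. By Hoeffding's inequality for the real and imaginary parts, it is within $\delta/2$ of the mean except with probability $4e^{-M\delta^2/32}$.

Monomials of degree less than $h$ are $h$-Lipschitz on $\bD$ in the $\ell_\infty$ metric. So it suffices to have this bound on a $\delta/(4h)$-net of $\bD$, and such a net has $(O(h/\delta))^{2n}$ points. There are at most $n^2h$ sampling steps. Hence for some $M=O(\delta^{-2}n\log(nh/\delta))$, all of them are good with probability at least $3/4$.

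Assume that they are. We show by induction that $\ms Y\le2$ after each round; this is true initially. Let $Y^-$ be the vector before round $m$. For every $l\le m$, the vector $P$ of round $l$ equals $[B(Y^-,Y^-)]_l$. So after round $m$, the residual in degrees at most $m$ has test norm at most
\[
\delta\ms{B(Y^-,Y^-)}\le4d\delta=\gamma\xi/4 .
\]
Lemma~\ref{lem:stab} completes the induction. It also gives $\nm{Y-[y]_{<h}}\le\xi/2$ at the end. Now use the tail bound in \eqref{eq:basic} and $g_{u,1}\le1$.
\end{proof}

The algorithm is polynomial in the bit model as well. Indeed, if $Q$ is a common denominator of the $p_v$, then $Q^mM^{m-1}$ is a common denominator of the coefficients of degree $m$.

\section{The deterministic algorithm}

Fix $K=8/\gamma=1152d^2/\alpha^3$.

\subsection{Operators and sparsified products}

An \emph{operator} is a finite formal sum $T=\sum c_{\mu,A}\,x^\mu\sigma_A$ with real coefficients. It acts on power series and on set functions. Composition is given by
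\[
(x^\mu\sigma_A)(x^\nu\sigma_{A'})=\one[A\cap\supp\nu=\emptyset]\;x^{\mu+\nu}\sigma_{A\cup A'} .
\]
The degree of the term $x^\mu\sigma_A$ is $|\mu|$. Define
\[
\ms T=\sum|c_{\mu,A}|,\qquad
\nm T=\sum_m\ \max_{x\in\bD,\ C\subseteq V}\ \Big|\sum_{|\mu|=m,\ A}c_{\mu,A}\,x^\mu\,\one[A\cap C=\emptyset]\Big| .
\]
We call the pair $(x,C)$ a \emph{test}. Again $\nm T\le\ms T$, with equality if $T\succeq0$. For a $\cT\times\cT$ matrix of operators, put $\nm T=\max_\tau\sum_{\tau'}\nm{T_{\tau\tau'}}g_{\tau'}/g_\tau$, and likewise for the mass. If $X$ is such a matrix, or a vector of series, then
\begin{equation}\label{eq:mult}
\ms{TX}\le\ms T\ms X,\qquad\nm{TX}\le\ms T\nm X,\qquad\nm{TX}\le\nm T\ms X .
\end{equation}
It is enough to check these for single entries, and the first is clear. For the second, a term $x^\mu\sigma_A$ of $T$ evaluates $X$ at the test $(x,C)$ with the coordinates in $A$ set to zero. For the third, a term $x^\nu\sigma_{A'}$ of $X$ evaluates $T$ at the test $(x,C\cup\supp\nu)$. In both cases the value is then multiplied by a number of modulus at most $1$.

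The \emph{Jacobian} $J(\phi)$ is the matrix of operators defined by $J(\phi)\psi=B(\phi,\psi)+B(\psi,\phi)$. For each $j$ with $i\le j\le d_u$, its row $(u,i)$ has the entry $(\sigma_{A_{u,j}}\phi_{c_j,1})\sigma_\emptyset$ in column $(u,j)$, and the entry $\phi_{u,j}\sigma_{A_{u,j}}$ in column $(c_j,1)$. Hence $\ms{J(\phi)}\le2d\ms\phi$.

We use the theorem of Batson, Spielman and Srivastava \cite{BSS}. Given $\delta\in(0,1)$ and a weighted graph on $k$ vertices, it finds, deterministically and in polynomial time, a reweighted subgraph with $O(k/\delta^2)$ edges whose Laplacian quadratic form is within a factor $1\pm\delta$ of the original one.

\begin{lemma}[\textbf{Sparsified product}]\label{lem:sparse}
Let $T\succeq0$ be a matrix of operators, and let $X\succeq0$ be a matrix of operators or a vector of polynomials. Suppose that together they have $s$ terms, all of degree less than $H$. For $\delta\in(0,1)$ one can compute, in deterministic time $\poly(n,H,s,1/\delta)$, a reweighting $T\odot X\succeq0$ of $O(n^2Hs/\delta^2)$ of the terms of $TX$ such that
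\[
\nm{T\odot X-TX}\le\delta\ms{TX},\qquad\ms{T\odot X}\le2\ms{TX}.
\]
\end{lemma}

\begin{proof}
We treat matrices; for vectors, omit $\tau''$ and $A'$. Fix types $\tau,\tau',\tau''$ and degrees $m,m'$. Form a bipartite graph whose left vertices are the terms $c\,x^\mu\sigma_A$ of $[T_{\tau\tau'}]_m$ and whose right vertices are the terms $c'x^\nu\sigma_{A'}$ of $[X_{\tau'\tau''}]_{m'}$. Join two terms by an edge of weight $cc'$ if $A\cap\supp\nu=\emptyset$. The edges are then the nonzero terms of the product. Let $W$ be their total weight.

At a test $(x,C)$, the product term without its weight has the value
\[
\big(x^\mu\one[A\cap C=\emptyset]\big)\cdot\big(x^\nu\one[A'\cap C=\emptyset]\big).
\]
So every test evaluates the product as $\sum_{ij}w_{ij}\phi_i\psi_j$, where $w_{ij}$ are the edge weights and $|\phi_i|,|\psi_j|\le1$. For real $\phi$ and $\psi$,
\[
4\sum w_{ij}\phi_i\psi_j=\sum w_{ij}(\phi_i+\psi_j)^2-\sum w_{ij}(\phi_i-\psi_j)^2 .
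\]
The two sums on the right are values of the Laplacian form, and they add up to at most $4W$. A sparsifier of accuracy $\delta/4$ therefore changes $\sum w_{ij}\phi_i\psi_j$ by at most $\delta W/4$. For complex $\phi$ and $\psi$, splitting into real and imaginary parts bounds the change by $\delta W$.

Sparsify each of these graphs and add the results. This gives the first bound. The second follows because the two norms agree on nonnegative objects. Each term of $T$ or $X$ is a vertex of at most $n^2H$ graphs, which bounds the number of terms.
\end{proof}

\subsection{Doubling the degree}\label{sec:double}

We maintain an approximation $Y$ to $y$ and an approximation $U$ to $(I-J(Y))^{-1}$, both in degrees less than $h$. Their residuals are
\[
\rho=[Y-a-B(Y,Y)]_{<h},\qquad\cR=[(I-J(Y))U-I]_{<h}.
\]

\begin{lemma}\label{lem:U}
Let $Y$ be as in Lemma~\ref{lem:stab}, with $h<\infty$. If $U\succeq0$ has degree less than $h$ and $\nm\cR\le1$, then $\ms U\le K$.
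\end{lemma}

\begin{proof}
Let $\psi=Ug$. From $U=I+[J(Y)U]_{<h}+\cR$ we get $\psi\le2g+J(Y)\psi$ as set functions. Let $D=w-Y$, which is nonnegative by Lemma~\ref{lem:stab}. Since $Y\le a+B(Y,Y)+\gamma g/2$,
\[
0\le J(Y)D\le B(w,w)-B(Y,Y)\le D-\gamma g/2 .
\]
In particular $D>0$. Let $\kappa$ be the maximum of $\psi/D$ over all types and sets. Where this maximum is attained, $\kappa D\le2g+\kappa(D-\gamma g/2)$, so $\kappa\le4/\gamma$. Hence $\psi\le\kappa w\le Kg$. Finally, $\ms U=\max_\tau\psi_\tau(V)/g_\tau$.
\end{proof}

\begin{proposition}\label{prop:newton}
Let $H=2^L$ with $L\ge1$, and let $0<\eta\le\gamma/2$. In deterministic time $(nH/\eta)^{O(L)}$ one can compute $Y,U\succeq0$ of degree less than $H$, where $Y$ has no constant term, such that for $h=H$,
\[
\nm\rho\le\eta,\qquad\nm\cR\le\eta,\qquad\ms Y\le2,\qquad\ms U\le K .
\]
\end{proposition}

\begin{proof}
Use Lemma~\ref{lem:sparse} with $\delta=\eta/(6L^2K^8)$. Start from $Y=0$ and $U=I$. For $k=0,\dots,L-1$, put $h=2^k$ and replace $(Y,U)$ by $(Y',U')$, where
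\begin{align*}
b&=\big[a+\tfrac12J(Y)\odot Y\big]_{[h,2h)},&Y'&=Y+[U\odot b]_{<2h},\\
T_k&=\big[J(Y')\odot U\big]_{[h,2h)},&U'&=U+[U\odot T_k]_{<2h}.
\end{align*}
Each step multiplies the number of terms by $(nH/\delta)^{O(1)}$. As $K\le4/\eta$, this gives the running time. Let $e_1,e_2,e_3,e_4$ be the differences between $b,Y',T_k,U'$ and the same expressions with $\odot$ replaced by the exact product. They are supported in degrees $[h,2h)$.

We prove by induction that after $k$ steps,
\begin{equation}\label{eq:inv}
\nm\rho\le6k^2K^8\delta,\qquad\nm\cR\le6kK^7\delta .
\end{equation}
Both bounds are at most $\eta$, so they imply $\ms Y\le2$ and $\ms U\le K$ by Lemmas~\ref{lem:stab} and~\ref{lem:U}. Both residuals vanish for $k=0$. Assume \eqref{eq:inv} up to $k$. Below, $\equiv$ denotes equality in degrees less than $2h$.

\emph{The residual of $Y'$.}
We have $\ms b\le1+8d\le K$, $\nm{e_1}\le4d\delta$ and $\nm{e_2}\le K^2\delta$. The increment $Y'-Y\equiv Ub+e_2$ starts in degree $h$, so its square under $B$ can be ignored. Also $Y-a-B(Y,Y)\equiv\rho-b+e_1$ and $(I-J(Y))Ub\equiv(I+\cR)b$. Hence
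\[
\rho'\equiv\rho-b+e_1+(I-J(Y))(Ub+e_2)\equiv\rho+e_1+\cR b+(I-J(Y))e_2 .
\]
By \eqref{eq:mult}, $\nm{\rho'}\le\nm\rho+K\nm\cR+K^4\delta\le6(k+1)^2K^8\delta$. In particular $\ms{Y'}\le2$.

\emph{The residual of $U'$.}
Now $\ms{T_k}\le8dK\le K^2$, $\nm{e_3}\le4dK\delta$, $\nm{e_4}\le K^3\delta$ and $\ms{U'}\le3K^3$. Since $J(Y')$ and $J(Y)$ agree below degree $h$, we have $(I-J(Y'))U\equiv I+\cR-T_k+e_3$. Define the linear map $\Lambda_kX=[X(I+T_k)]_{<2^{k+1}}$. As $T_k$ starts in degree $h$, we obtain
\begin{equation}\label{eq:lin}
U'=\Lambda_kU+e_4,\qquad\cR'=\Lambda_k\cR+e_5,\qquad e_5=e_3+[(I-J(Y'))e_4]_{<2h}.
\end{equation}
Here $\nm{e_5}\le K^4\delta$. Bounding each map $\Lambda_k$ separately would lose a factor $K^2$ per step, so we bound their compositions instead. Let $\Pi=\Lambda_k\cdots\Lambda_0I\succeq0$. We claim that for $j\le k$ and for $X$ of degree less than $2^{j+1}$,
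\begin{equation}\label{eq:comp}
\nm{\Lambda_k\cdots\Lambda_{j+1}X}\le\nm X\ms\Pi .
\end{equation}
Suppose first that $X$ is homogeneous of degree $m$. Then $\Lambda_k\cdots\Lambda_{j+1}X=X\Pi^{(m)}$, where $\Pi^{(m)}$ is obtained from $I$ by the same multiplications with every truncation degree lowered by $m$. All $T_i$ are nonnegative and $\Lambda_j\cdots\Lambda_0I\succeq I$, so
\[
0\preceq\Pi^{(m)}\preceq\Lambda_k\cdots\Lambda_{j+1}I\preceq\Pi .
\]
For general $X$, apply this and \eqref{eq:mult} to each homogeneous part of each entry, and sum within each row. This proves \eqref{eq:comp}.

Unroll \eqref{eq:lin} over steps $0,\dots,k$. The first recurrence and \eqref{eq:comp} give
\[
\ms\Pi=\nm\Pi\le3K^3+(k+1)K^3\delta\,\ms\Pi ,
\]
so $\ms\Pi\le6K^3$. The second then gives $\nm{\cR'}\le(k+1)K^4\delta\cdot6K^3$, which completes the induction.
\end{proof}

\subsection{Summing the remaining terms}\label{sec:finish}

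We now prove Theorem~\ref{thm:det}. Let $\theta=1/(1+\alpha)$. By \eqref{eq:norm} and Claim~\ref{clm:reduce}, it suffices to approximate $R_u(\theta x)$ with additive error $\xi$, for a given $u\in V$ and a given $x\in\bD$.

Let $H$ be the least power of two with $\theta^H\le K^{-5}$. Then $H=O(\alpha^{-1}\log(d/\alpha))$, and so $\log H=O(\log(\alpha^{-1}\log d))$. Apply Proposition~\ref{prop:newton} with $\eta=\gamma\xi/12$. This takes the time allowed by the theorem. Everything that follows is polynomial in the size of its output and in $n$, $H$ and $1/\xi$.

\paragraph{The equation for the remainder.}
Compute exactly $b=[B(Y,Y)]_{\ge H}$ and $T=[J(Y)U]_{\ge H}$. Then
\[
Y-a-B(Y,Y)=\rho-b,\qquad(I-J(Y))U=I+\cR-T .
\]
Multiply every variable by $\theta$ in $a,y,Y,U,\rho,\cR,b,T$, and keep the same names. The two identities persist, no norm increases, and now $\ms b\le4d\theta^H\le K^{-4}$ and $\ms T\le4dK\theta^H\le K^{-3}$. Define
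\[
\Phi(X)=b+TX+B(UX,UX).
\]
On the ball $\ms X\le2K^{-4}$ we have
\begin{equation}\label{eq:ball}
\ms{\Phi(X)}\le K^{-4}+2K^{-7}+4dK^{-6}\le2K^{-4},\qquad\ms{T+J(UX)U}\le\tfrac12 .
\end{equation}
Since $\Phi$ is quadratic,
\begin{equation}\label{eq:diff}
\Phi(X)-\Phi(X')=\big(T+J(U\tfrac{X+X'}2)\,U\big)(X-X').
\end{equation}
So $\Phi$ contracts the ball by a factor $\frac12$. Its fixed point $X_*=\lim_N\Phi^N(0)$ is nonnegative and has no constant term. The series $\tilde y=Y+UX_*$ has residual
\[
\tilde y-a-B(\tilde y,\tilde y)=\rho-b+(I+\cR-T)X_*-B(UX_*,UX_*)=\rho+\cR X_*,
\]
whose test norm is at most $2\eta$. Lemma~\ref{lem:stab} with $h=\infty$ gives $\nm{\tilde y-y}\le\xi/3$. For $N=\lceil\log_2(3/\xi)\rceil$ we also have $\ms{UX_*-U\Phi^N(0)}\le2^{-N}\le\xi/3$. It remains to approximate $(U\Phi^N(0))_{u,1}(x)$ with additive error $\xi/3$.

\paragraph{Compression in $L^2$.}
This step follows Yin and Zhang \cite{YZ}. For a nonnegative matrix $Q$ of operators, let $Q^\circ$ be obtained by replacing every monomial $x^\mu$ by $1$. This preserves the mass. On vectors of numbers define
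\[
\Phi^\circ(s)=b(\one)+T^\circ s+B(U^\circ s,U^\circ s).
\]
This map is monotone on nonnegative vectors, and $\Phi(X)(\one)\le\Phi^\circ(X(\one))$ for $X\succeq0$. The estimates \eqref{eq:ball} apply to it as well. Compute
\[
s=(\Phi^\circ)^N(0)\le2K^{-4}g,\qquad P=T^\circ+J(U^\circ s)\,U^\circ,\qquad\text{so that }\ms P\le\tfrac12 .
\]
For $0\le\ell<N$ and $\tau\in\cT$, define a measure $\nu_{\ell,\tau}$ on subsets of $V$ by
\[
(U^\circ P^\ell)_{(u,1),\tau}=\sum_A\nu_{\ell,\tau}(A)\,\sigma_A .
\]
Its total weight $|\nu_{\ell,\tau}|$ satisfies $\sum_\tau|\nu_{\ell,\tau}|\,g_\tau\le K2^{-\ell}$. We do not expand these measures. For any $C\subseteq V$, the assignment $\sigma_A\mapsto\one[A\cap C=\emptyset]$ is multiplicative. So $\nu_{\ell,\tau}\{A:A\cap C=\emptyset\}$ is an entry of a product of $\ell+1$ numerical matrices, and we can compute it.

Regard a polynomial $\phi$ as the function $A\mapsto(\sigma_A\phi)(x)$ in $L^2(\nu_{\ell,\tau}/|\nu_{\ell,\tau}|)$. Monomials have norm at most $1$. The inner product of two monomials is computable, by taking $C$ to be the union of their supports.

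Let $\phi\succeq0$ be a nonzero polynomial with explicitly listed terms, and let $\bar\phi=\phi/\phi(\one)$. Choose monomials $\chi_1,\dots,\chi_M$ of $\phi$ in turn, with $\chi_k$ minimizing the $L^2$ norm of $\sum_{i\le k}(\chi_i-\bar\phi)$. A monomial drawn according to the coefficients of $\bar\phi$ would increase the squared norm by at most $1$ in expectation. Hence the chosen one increases it by at most $1$. The \emph{compression} $\frac{\phi(\one)}M\sum_i\chi_i$ therefore has the same mass as $\phi$, and is within $\phi(\one)/\sqrt M$ of $\phi$ in $L^2$. If $\nu_{\ell,\tau}=0$, choose the monomials arbitrarily. The zero polynomial is left unchanged.

Put $M=\lceil9/\xi^2\rceil$ and $\widehat X^{(N)}=0$. For $\ell=N-1,\dots,0$, let $\widehat X^{(\ell)}_\tau$ be the compression of $\Phi(\widehat X^{(\ell+1)})_\tau$ with respect to $\nu_{\ell,\tau}$. All degrees are $O(2^NH)$. The algorithm outputs $(Y+U\widehat X^{(0)})_{u,1}(x)$.

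To bound the error, let $X^{(\ell)}=\Phi^{N-\ell}(0)$. By monotonicity, $X^{(\ell)}(\one)\le s$ and $\widehat X^{(\ell)}(\one)\le s$. Let $x_S$ be $x$ with the coordinates outside $S$ set to zero, and define the set functions
\[
\Delta^{(\ell)}(S)=\big|\widehat X^{(\ell)}(x_S)-X^{(\ell)}(x_S)\big|,\qquad
E^{(\ell)}(S)=\big|\widehat X^{(\ell)}(x_S)-\Phi(\widehat X^{(\ell+1)})(x_S)\big| .
\]
Monomials have modulus at most $1$ on $\bD$. So \eqref{eq:diff} and the triangle inequality give $\Delta^{(\ell)}\le E^{(\ell)}+P\Delta^{(\ell+1)}$. Unrolling this and applying the Cauchy--Schwarz inequality,
\begin{align*}
\big|(U\widehat X^{(0)}-UX^{(0)})_{u,1}(x)\big|
&\le\sum_{\ell,\tau}\sum_A\nu_{\ell,\tau}(A)\,E^{(\ell)}_\tau(V\setminus A)\\
&\le\sum_{\ell,\tau}|\nu_{\ell,\tau}|\frac{s_\tau}{\sqrt M}\le\frac{4K^{-3}}{\sqrt M}\le\frac\xi3 .
\end{align*}
This proves Theorem~\ref{thm:det}.\qed

\section{Testing membership in Shearer's region}

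We use the following bounds from \cite[Lemma 5.2]{HSV}. For $p\in\cS$ with positive entries, let
\[
\varsigma(p)=Z_G(-p)\Big/\sum_vp_v\,Z_{G-\Gamma^+(v)}(-p).
\]
Then $(1+s)p\in\cS$ for $0\le s<\varsigma(p)$, and $(1+n\varsigma(p))p\notin\cS$. The search below is also taken from \cite{HSV}.

\begin{proof}[Proof of Theorem~\ref{thm:member}]
Delete the vertices with $p_v=0$, and rescale so that $\max_vp_v=1$. Then $\lambda_G(p)\le1$. We maintain a number $t$ such that $tp$ has slack $\epsilon/(8n)$. The initial value $t=1/(4n)$ qualifies, because $|Z_G(z)-1|\le e^{1/2}-1<1$ when $|z|\le2tp$.

In each round, use $n+1$ evaluations with constant relative error to compute $\hat\varsigma$ between $\varsigma(tp)/4$ and $\varsigma(tp)/2$. If $\hat\varsigma\le\epsilon/(4n)$, then $\varsigma(tp)\le\epsilon/n$, so $t\le\lambda_G(p)\le(1+\epsilon)t$, and we output $t$. Otherwise $\varsigma(tp)>\epsilon/(2n)$, and we multiply $t$ by $1+\epsilon/(8n)$. The slack is maintained, because $(1+\frac\epsilon{8n})^2<1+\frac\epsilon{2n}$.

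There are $O(\epsilon^{-1}n\log(4n))$ rounds, so the time bounds follow from Theorems~\ref{thm:rand} and~\ref{thm:det}. In the randomized case, we take medians of repeated evaluations to make the total failure probability at most $1/4$. Finally, in the original scaling, $(1+\epsilon)p\in\cS$ implies that the output exceeds $1$, and $p\notin\cS$ implies that it is at most $1$.
\end{proof}

\section{Application to the Lov\'asz Local Lemma}

By \cite[Theorem 2.10]{SS}, a vector $p\ge0$ lies in $\cS$ if and only if it is joined to the origin by a path in $[0,\infty)^V$ along which $Z_G(-\,\cdot\,)$ is positive.

\begin{proof}[Proof of Theorem~\ref{thm:lll}]
We fix the bits one at a time. Let $p$ be the current vector of conditional probabilities, and let $p^0$ and $p^1$ be the vectors obtained by fixing the next bit. Then $p$ lies on the segment from $p^0$ to $p^1$. The coordinates that vary on this segment form a clique of $G$. So for each $t<\lambda_G(p)$, the function $Z_G(-t\,\cdot\,)$ is affine on the segment, as observed in \cite[Section 4]{HSV}. It is positive at $p$, and hence on the whole part of the segment between $p$ and one of the two endpoints. The path criterion now gives
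\[
\max\{\lambda_G(p^0),\lambda_G(p^1)\}\ge\lambda_G(p).
\]

Estimate both numbers on the left by Theorem~\ref{thm:member} with $\epsilon=\alpha/(2m)$, where $\lambda_G(0)=\infty$. Fix the bit according to the larger estimate. Initially $\lambda_G(p)>1+\alpha$, and the $m$ steps together lose a factor at most $(1+\epsilon)^m\le1+\alpha$. The final vector therefore lies in $\cS$, so its entries are less than $1$. They are also in $\{0,1\}$. Hence no event occurs.
\end{proof}

\section{Conclusions and open questions}

For randomized algorithms, approximation inside Shearer's region is polynomial in all of $n$, $1/\alpha$ and $1/\epsilon$. We have not proved the corresponding deterministic statement.

\begin{question}
Is there a deterministic algorithm for the problem of Theorem~\ref{thm:rand} with running time $\poly(n,1/\alpha,1/\epsilon)$?
\end{question}

The loss in Theorem~\ref{thm:det} has a single source. Sampling returns a list whose length does not depend on the length of its input, whereas Lemma~\ref{lem:sparse} returns a list that is longer than its two factors. By the proof of Theorem~\ref{thm:sketch}, the answer would be yes if every explicit convex combination of monomials of degree less than $h$ could be replaced, in deterministic polynomial time, by a convex combination of $\poly(n,h,1/\delta)$ of them that is within $\delta$ of it on the whole polydisc. We do not know how to do this.

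\end{document}
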